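\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\def\bfa{{\mathbf a}}\def\bfn{{\mathbf n}}\def\bfu{{\mathbf u}}
\def\bfv{{\mathbf v}}\def\bfw{{\mathbf w}}\def\bfx{{\mathbf x}}\def\bfy{{\mathbf y}}
\def\bfalp{{\boldsymbol\alpha}}\def\bfbet{{\boldsymbol\beta}}\def\bfxi{{\boldsymbol\xi}}
\def\dbE{{\mathbb E}}\def\dbH{{\mathbb H}}\def\dbP{{\mathbb P}}
\def\dbQ{{\mathbb Q}}\def\dbR{{\mathbb R}}\def\dbZ{{\mathbb Z}}
\def\grJ{{\mathfrak J}}\def\grM{{\mathfrak M}}\def\grN{{\mathfrak N}}\def\grS{{\mathfrak S}}
\def\eps{\varepsilon}\def\le{\leqslant}\def\ge{\geqslant}
\def\d{{\,{\rm d}}}

\begin{document}
\title[Subconvexity in arbitrary degree]{Subconvexity for additive equations:\\ systems of arbitrary degree}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
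We consider systems of diagonal equations of degree $k$ whose variables fall into blocks. For every $k$ and every $\delta>0$ we give a class of such systems, having at most $1+\delta$ times as many variables as the total degree, for which the non-singular Hasse principle and weak approximation hold, together with a lower bound of the expected order for the number of solutions. The convexity barrier corresponds to the factor $2$, and the factor $1$ cannot be lowered. The main tool is an entropy inequality for $k$th powers with many prime factors.
\end{abstract}
\maketitle

\section{Introduction}
Take a system of homogeneous equations in $s$ variables whose degrees add up to $D$. As soon as $s>D$, local densities predict about $B^{s-D}$ integral solutions of height at most $B$. Square-root cancellation in the exponential sums of the Hardy--Littlewood method leaves an error of size $B^{s/2}$, so the method ordinarily stops at $s=2D$. This is the convexity barrier. Br\"udern and Wooley \cite{BW} crossed it for certain pairs of cubic equations, with $s=11$ and $D=6$. We show that for systems with the same kind of block structure, the factor $2$ can be replaced by any number exceeding $1$, whatever the degree.

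A matrix with $h$ rows and at least $h$ columns is \emph{highly non-singular} if any $h$ of its columns are linearly independent. Write $\bfx^k$ for the vector of $k$th powers of the coordinates of $\bfx$. Let $A_1,\ldots,A_t$ be integral $r\times l$ matrices and $C_1,\ldots,C_t$ integral $r\times m$ matrices. Denote by $N(B)$ the number of solutions of
\begin{equation}\label{1.1}
A_j\bfx^k+C_j\bfy_j^k={\mathbf 0}\qquad(1\le j\le t)
\end{equation}
in integers of absolute value at most $B$. Here $s=l+tm$ and $D=ktr$. The system of \cite{BW} has this shape, with $k=3$, $r=1$ and $t=2$. A solution is \emph{non-singular} if the Jacobian matrix has full rank there.

\begin{theorem}\label{theorem1.1}
For $0<\delta\le1$ there is a number $C(\delta)$ with the following property. Let $k\ge2$, $t\ge1$, $r\ge C(\delta)\log k$ and $l,m\ge(1+\delta)kr$. Suppose that the matrices $A_j$ and $C_j$ are highly non-singular, and that $(\ref{1.1})$ has non-singular solutions over $\dbR$ and over every $\dbQ_p$. Then $N(B)\gg B^{s-D}$.
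\end{theorem}

With the least admissible $l$ and $m$, the ratio $s/D$ is about $(1+\delta)(1+1/t)$. Three blocks, as in \cite{BW}, therefore bring it close to $3/2$ with only $O(\log k)$ equations. More blocks bring it as close to $1$ as we please. This is the natural limit, since the predicted exponent $s-D$ is positive only for $s>D$.

For large $k$, earlier methods stay well above the barrier. In \cite[\S11]{BW} the case $r=1$, $t=2$ requires $s\ge(\frac34+o(1))D\log k$. Chow and Dietmann \cite{CD} have recently removed the logarithm from Waring's problem. The refinement of Davidson \cite{Dav} represents almost all admissible integers with about $3.44k$ summands, but blocks of that length still cost more than $2k$ variables per equation. For $k=2$ and $k=3$ essentially sharp mean values are known (see \cite{BW2016} for systems of cubes), so the main interest of Theorem \ref{theorem1.1} lies in higher degrees. Other subconvex applications of the circle method rest on translation invariance \cite{WooHK,WooV} or on the geometry of a special cubic form \cite{BMW}.

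Theorem \ref{theorem1.1} is a case of a criterion that applies to general diagonal systems
\begin{equation}\label{1.2}
a_{e1}x_1^k+\ldots+a_{es}x_s^k=0\qquad(1\le e\le R)
\end{equation}
with integral coefficients. Divide the variables into blocks $\bfx_0,\ldots,\bfx_t$, of sizes $m_0,\ldots,m_t$, and suppose that at least two blocks occur in each equation. For $i<j$, let $E_{ij}$ be the set of equations in which the last two blocks to occur are $\bfx_i$ and $\bfx_j$. Put $E_{jj}=\emptyset$ and $E_j=\bigcup_{i<j}E_{ij}$. For $i\le j$, let $M_{ij}$ be the matrix of coefficients of $\bfx_i$ in the equations $E_i\cup E_{ij}$. We call the system \emph{$\delta$-ample} if every $M_{ij}$ having at least one row is highly non-singular, and
$$m_i\ge(1+\delta)k(|E_i|+|E_{ij}|)\qquad(0\le i\le j\le t).$$
In any equation, the coefficients of the blocks before the last two are unrestricted.

\begin{theorem}\label{theorem1.2}
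Let $k\ge2$ and $0<\delta\le1$. Suppose that $(\ref{1.2})$ is $\delta$-ample, and that $m_i\ge C(\delta)k\log k$ for each $i$. Let $U_\infty\subset\dbR^s$ be bounded and open, and let $U_p\subseteq\dbZ_p^s$ be open, with $U_p=\dbZ_p^s$ for all but finitely many $p$. If each of these sets contains a non-singular solution, then $(\ref{1.2})$ has $\gg B^{s-kR}$ integral solutions with $\bfx/B\in U_\infty$ and $\bfx\in U_p$ for all $p$.
\end{theorem}

To recover Theorem \ref{theorem1.1}, take $\bfx_0=\bfx$, $\bfx_j=\bfy_j$ and $U_\infty=(-1,1)^s$. The matrices $M_{ij}$ are then the $A_j$ and the $C_j$. Theorem \ref{theorem1.2} also gives weak approximation on the non-singular locus, so our lower bounds do not come from linear spaces of solutions. As in \cite{BW}, we obtain no matching upper bound. Some block structure is also needed: for a highly non-singular system our method requires $s\ge(2+\delta)D$ (see \S8).

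The proof rests on Lemma \ref{lemma3.1}. Let $x\asymp B$ be a random integer with many prime factors, and let $Z=O(B^k)$ be \emph{any} random integer independent of $x$. Apart from small losses, the lemma asserts that
$$\dbH(Z+x^k)\ge(1-1/k)\dbH(Z)+(1/k)\log B^k,$$
where $\dbH$ is Shannon entropy. Thus adding $x^k$ is as good as adding, with probability $1/k$, an integer uniformly distributed up to $B^k$. For one equation this gives the factor $(1-1/k)^m$ familiar from Vaughan's iterative method \cite{Vau1989}. For $h$ forms in $m$ variables it shows that the entropy is at least $\log B^k$ times the expected rank of a random set of about $m/k$ columns. That rank is nearly $h$ once $m\ge(1+\delta)kh$ and $h$ is large.

Several ideas come from elsewhere. The use of blocks, and the removal of values with too many representations, are taken from \cite{BW}. Variables with prescribed prime factors are used by Chow and Dietmann \cite{CD}, and with a free cofactor by Davidson \cite{Dav}. The comparison of noise with a random subset of coordinates is known in information theory \cite{PW,Sam}. Gluing solutions by conditional sampling is standard in work on Sidorenko's conjecture, and is applied to linear systems in \cite{KLM}.

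Throughout, $B$ is sufficiently large and $e(z)=e^{2\pi iz}$. Implicit constants may depend on all the fixed data, and a statement containing $\eps$ is asserted for every $\eps>0$.

\section{Preliminary considerations}
In \S\S2--6 we study one block. Fix a highly non-singular integral matrix with $h\ge1$ rows and columns $\bfv_1,\ldots,\bfv_m$, where $m\ge(1+\delta)kh$ and $m\ge C(\delta)k\log k$. Put
$$K=\lceil8/\delta\rceil,\quad\lambda=\frac{1-1/K}{k},\quad\Lambda=m^6,\quad J=\Lambda^{4K+3},\quad\eta=\frac1J,\quad P=B^{(1-1/K)/J}.$$
By taking $C(\delta)$ large, we may assume that $m$ exceeds any required absolute constant, and that
\begin{equation}\label{2.1}
m\ge2K,\qquad m\ge k(h+2),\qquad\exp(-\delta^2m/(64k))\le\eta.
\end{equation}

Fix $\xi>0$, $0<\gamma\le\frac12$, a modulus $M\ge1$ and an integer $b$. Choose any numbers $P_1,\ldots,P_J\in[P,P^{1+\eta}]$, and define $Y$ by $YP_1\cdots P_J=\xi B$. Then
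\begin{equation}\label{2.2}
B^{1/(2K)}\le B^{1/K-\eta}\ll Y\ll B^{1/K}.
\end{equation}
Let $\Omega_0$ be the set of integers $y\equiv b\pmod M$ with $|y/Y-1|<\gamma$. For $1\le j\le J$, let $\Omega_j$ be the set of primes $p\equiv1\pmod M$ with $|p/P_j-1|<\gamma$. Write $\Omega=\Omega_0\times\cdots\times\Omega_J$. A \emph{test variable} is the product
$$x=yp_1\cdots p_J,$$
where $\bfu=(y,p_1,\ldots,p_J)$ is uniformly distributed on $\Omega$. It satisfies $x\equiv b\pmod M$, and $x/B$ is close to $\xi$ when $\gamma$ is small enough. All estimates below are uniform in the choice of the $P_j$.

Let $x_1,\ldots,x_m$ be independent test variables. They share $\gamma$ and $M$, but each has its own $\xi_i$, $b_i$ and $P_j$. Put
$$\bfw=\bfv_1x_1^k+\ldots+\bfv_mx_m^k\qquad\text{and}\qquad\varrho(\bfn)=\dbP(\bfw=\bfn).$$
The local models for $\bfw$ are the sums $\sum_i\bfv_it_i^k$ with independent $t_i$. Let $\grJ$ be the density of this sum on $\dbR^h$ when $t_i/\xi_i$ is a product of $J+1$ independent variables, each uniform on $[1-\gamma,1+\gamma]$. Let $\sigma_p$ be its density on $\dbZ_p^h$ when $t_i$ is uniform on $b_i+M\dbZ_p$.

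\begin{theorem}\label{theorem2.1}
The densities $\grJ$ and $\sigma_p$ exist and are continuous, and the series $\sum_p\sup|\sigma_p-1|$ converges. With $\grS=\prod_p\sigma_p$, one has
$$\sum_{\bfn\in\dbZ^h}\bigl|\varrho(\bfn)-B^{-kh}\grS(\bfn)\grJ(\bfn/B^k)\bigr|=o(1)\qquad(B\to\infty).$$
\end{theorem}

We prove this in \S\S3--6. Besides the chain rule, and the fact that conditioning does not increase entropy, we need one consequence of Jensen's inequality. Let $U$ and $V$ be random variables with finite ranges, let $U$ take values in a finite set $\mathcal U$, and let $w\ge0$ satisfy $w(U,V)>0$ almost surely. Then
\begin{equation}\label{2.3}
\dbH(U\mid V)\le\dbE\log\sum_{u\in\mathcal U}w(u,V)-\dbE\log w(U,V).
\end{equation}
In particular, if $\dbH(U\mid V)\ge\log|\mathcal U|-d$, then
\begin{equation}\label{2.4}
\dbE\log w(U,V)\le d+\log\max_v\Bigl(\frac1{|\mathcal U|}\sum_{u\in\mathcal U}w(u,v)\Bigr).
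\end{equation}

\section{An entropy inequality}
Later we shall condition on events of small probability. We therefore allow $\bfu$ to be neither uniform nor independent of $Z$.

\begin{lemma}\label{lemma3.1}
Let $\bfu=(y,p_1,\ldots,p_J)\in\Omega$ and an integer $Z\in[-C_0B^k,C_0B^k]$ have any joint distribution. Put $x=yp_1\cdots p_J$ and $d=\log|\Omega|-\dbH(\bfu\mid Z)$. If $B$ is large in terms of $C_0$ and the fixed data, then
$$\dbH(Z+x^k)\ge(1-\lambda)\dbH(Z)+\lambda\log B^k-m^4(d+\eta\log B).$$
\end{lemma}

\begin{proof}
Write $S=Z+x^k$. The pairs $(S,\bfu)$ and $(Z,\bfu)$ determine each other, so
\begin{equation}\label{3.1}
\dbH(S)=\dbH(Z)+\log|\Omega|-d-\dbH(\bfu\mid S).
\end{equation}
We bound the last term by recovering the factors of $x$ from $S$ one at a time. For $0\le j\le J$, put $q_j=yp_1\cdots p_j$, let $Z_j$ be the least non-negative residue of $Z$ modulo $q_j^k$, and let $F_j=(y,p_1,\ldots,p_j,Z_j)$. Define
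$$e_0=\dbH(Z_0\mid y),\qquad e_j=\dbH(Z_j\mid F_{j-1},p_j)\quad(1\le j\le J).$$
Since $F_j$ determines $F_{j-1}$, the chain rule gives
$$\dbH(F_J)=\dbH(y)+\sum_{j=1}^J\dbH(p_j\mid F_{j-1})+\sum_{j=0}^Je_j.$$
Now $F_{j-1}$ is a function of $(Z,y,p_1,\ldots,p_{j-1})$, so the terms other than the $e_j$ total at least $\dbH(\bfu\mid Z)$. Also $\dbH(F_J)\le\dbH(Z)+\dbH(\bfu\mid Z)$. Hence
\begin{equation}\label{3.2}
e_0+e_1+\ldots+e_J\le\dbH(Z).
\end{equation}

We first bound $e_0$ from below. Let $y_1,\ldots,y_K$ be conditionally independent given $Z$, each pair $(Z,y_i)$ being distributed as $(Z,y)$. We have $\dbH(y\mid Z)\ge\log|\Omega_0|-d$, and therefore
$$\dbH(Z\mid y_1,\ldots,y_K)\ge\dbH(Z)-Kd.$$
The least common multiple of the $y_i$ is $O(B)$, and is at least $y_1\cdots y_K/\prod_{i<i'}(y_i,y_{i'})$. By (\ref{2.2}), once the $y_i$ and the residues of $Z$ modulo each $y_i^k$ are known, the number of possibilities for $Z$ is
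$$\ll B^{kK\eta}\prod_{i<i'}(y_i,y_{i'})^k.$$
The average of $(y,y')^{1/2}$ over $\Omega_0^2$ is $O(1)$, so (\ref{2.4}) gives $\dbE\log(y_i,y_{i'})\le4d+O(1)$. It follows that
$$\dbH(Z)-Kd\le Ke_0+kK\eta\log B+2kK^2d+O(1),$$
whence
\begin{equation}\label{3.3}
e_0\ge\dbH(Z)/K-3kKd-2k\eta\log B.
\end{equation}

Next let $1\le j\le J-k$ and put $L=\lfloor(J-j)/k\rfloor$. We claim that
\begin{equation}\label{3.4}
\dbH(p_j\mid S,F_{j-1})\le e_j/k+d/L+4k\eta\log P.
\end{equation}
Consider the integer
$$T=\lfloor S/q_{j-1}^k\rfloor=\lfloor Z/q_{j-1}^k\rfloor+(p_j\cdots p_J)^k.$$
Given $F_{j-1}$ and $p_j$, knowing $Z_j$ is equivalent to knowing $T$ modulo $p_j^k$. For $\pi\in\Omega_j$, let $w_\pi$ be the distribution of $T$ modulo $\pi^k$ conditional on $F_{j-1}$ and on $p_j=\pi$. If this condition has probability zero, let $w_\pi$ be uniform. Then $e_j=-\dbE\log w_{p_j}(T)$. Put
$$\ell=\sum_{\pi\in\Omega_j}w_\pi(T)^{1/k}.$$
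Each summand is a function of $\pi$, $S$ and $F_{j-1}$, so (\ref{2.3}) yields
\begin{equation}\label{3.5}
\dbH(p_j\mid S,F_{j-1})\le e_j/k+\dbE\log\ell.
\end{equation}
The exponent $1/k$ is chosen because H\"older's inequality gives
\begin{equation}\label{3.6}
\sum_{a\bmod\pi^k}w_\pi(a)^{1/k}\le\pi^{k-1}.
\end{equation}
Thus $\ell$ would have bounded mean if $T$ were equidistributed modulo each $\pi^k$.

Fix $V=(Z,y,p_1,\ldots,p_j)$, which determines the functions $w_\pi$. We estimate the mean of $\ell^L$ when $(p_{j+1},\ldots,p_J)$ is uniform on $\Omega_{j+1}\times\cdots\times\Omega_J$. The primes $\pi$ dividing $p_j\cdots p_J$ contribute at most $J$ to $\ell$. Let $\ell'$ be the contribution of the others. When $(\ell')^L$ is expanded, repeated factors may be dropped, since $w_\pi\le1$.

Consider then distinct $\pi_1,\ldots,\pi_n\in\Omega_j$, where $1\le n\le L$, and put $Q=(\pi_1\cdots\pi_n)^k\gg P^{kn}$. Fix the $p_i$ with $i>j+kn$. The product $v=p_{j+1}\cdots p_{j+kn}$ is $O(P^{(1+\eta)kn})$, and it takes each value with probability $O((P^{-1}\log B)^{kn})$. If $p_j\cdots p_J$ is coprime to $Q$, then the class of $T$ modulo $Q$ confines $v$ to at most $k^n$ classes modulo $Q$. So the probability that this coprimality holds, and that $T$ lies in a given class modulo $Q$, is
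$$\ll P^{(\eta-1)kn}(\log B)^{kn}.$$
Apply (\ref{3.6}) and the Chinese remainder theorem, and note that $\sum_{\pi\in\Omega_j}\pi^{k-1}\ll P^{(1+\eta)k}$. The mean of $\ell^L$ is then seen to be
$$\ll1+\sum_{n=1}^LP^{2\eta kn}(\log B)^{kn},$$
which is at most $P^{4\eta kL}$ for large $B$. Under the true distribution one has $\dbH(p_{j+1},\ldots,p_J\mid V)\ge\sum_{i>j}\log|\Omega_i|-d$. Hence (\ref{2.4}) gives $L\,\dbE\log\ell\le d+4\eta kL\log P$, and (\ref{3.4}) follows from (\ref{3.5}).

Since $S\equiv Z\pmod{q_{j-1}^k}$, the variables $(S,y,p_1,\ldots,p_{j-1})$ and $(S,F_{j-1})$ determine each other. Therefore
$$\dbH(\bfu\mid S)\le\log|\Omega_0|+\sum_{j=1}^J\dbH(p_j\mid S,F_{j-1}).$$
Each of the last $k$ summands is at most $\log|\Omega_j|\le2\eta\log B$. For the others we use (\ref{3.4}), followed by (\ref{3.2}) and (\ref{3.3}). This gives
$$\dbH(\bfu\mid S)\le\log|\Omega_0|+\lambda\dbH(Z)+(3K+k+k\log J)d+(6k+2)\eta\log B.$$
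Finally, $\log|\Omega|-\log|\Omega_0|\ge\lambda\log B^k-O(\log\log B)$. Since $k,K\le m$ and $\log J=6(4K+3)\log m$, the lemma follows from (\ref{3.1}).
\end{proof}

\section{Values with many representations}
We now apply Lemma \ref{lemma3.1} along each column in turn. For $\mathcal I\subseteq\{1,\ldots,m\}$, put $\bfw_{\mathcal I}=\sum_{i\in\mathcal I}\bfv_ix_i^k$ and $\varrho_{\mathcal I}(\bfn)=\dbP(\bfw_{\mathcal I}=\bfn)$.

\begin{lemma}\label{lemma4.1}
If $|\mathcal I|\ge(1-1/K)m$ and $\Delta\ge\Lambda\eta$, then
$$\dbP\bigl(\varrho_{\mathcal I}(\bfw_{\mathcal I})>B^{\Delta-kh}\bigr)\le B^{-\Delta/\Lambda}.$$
\end{lemma}

\begin{proof}
We may suppose that $\mathcal I=\{1,\ldots,n\}$ and that the event has probability $e^{-d}>0$. All entropies below are computed after conditioning on this event. Then $\bfw_{\mathcal I}$ takes at most $B^{kh-\Delta}$ values, so
\begin{equation}\label{4.1}
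\dbH(\bfw_{\mathcal I})\le(kh-\Delta)\log B.
\end{equation}
Let $\bfu_i\in\Omega^{(i)}$ be the vector of factors of $x_i$, and put
$$d_i=\log|\Omega^{(i)}|-\dbH(\bfu_i\mid\bfu_1,\ldots,\bfu_{i-1}).$$
These numbers are non-negative, and their sum is $d$.

Write $\bfw_i=\bfv_1x_1^k+\ldots+\bfv_ix_i^k$. For $I\subseteq\{i+1,\ldots,n\}$, let $V_I$ be the rational span of the columns indexed by $I$, and define
$$\Phi_i(I)=\dbH(\bfw_i\bmod V_I)+(\dim V_I)\log B^k.$$
We claim that
\begin{equation}\label{4.2}
\Phi_i(I)\ge(1-\lambda)\Phi_{i-1}(I)+\lambda\Phi_{i-1}(I\cup\{i\})-m^4(d_i+\eta\log B).
\end{equation}
If $\bfv_i\in V_I$, the three values of $\Phi$ are equal. Otherwise, take a rational linear form $\psi$ that vanishes on $V_I$ and has $\psi(\bfv_i)=1$. Put $Z=\lfloor\psi(\bfw_{i-1})\rfloor$. Let $G$ be the pair consisting of $\bfw_{i-1}\bmod V_{I\cup\{i\}}$ and the fractional part of $\psi(\bfw_{i-1})$. Then $\bfw_{i-1}\bmod V_I$ is equivalent to $(G,Z)$, and $\bfw_i\bmod V_I$ is equivalent to $(G,Z+x_i^k)$. Both $G$ and $Z$ are functions of $\bfu_1,\ldots,\bfu_{i-1}$. Applying Lemma \ref{lemma3.1} for each value of $G$ and averaging, we obtain
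$$\dbH(Z+x_i^k\mid G)\ge(1-\lambda)\dbH(Z\mid G)+\lambda\log B^k-m^4(d_i+\eta\log B).$$
Add $\dbH(G)$ to both sides. Since $\dbH(G)\ge\dbH(\bfw_{i-1}\bmod V_{I\cup\{i\}})$, this proves (\ref{4.2}).

Now let $I$ be a random subset of $\mathcal I$, containing each element independently with probability $\lambda$. Iterating (\ref{4.2}) gives
$$\dbH(\bfw_{\mathcal I})=\Phi_n(\emptyset)\ge\dbE(\dim V_I)\log B^k-m^4d-m^5\eta\log B.$$
High non-singularity means that $\dim V_I=\min(|I|,h)$. The mean $\mu$ of $|I|$ is at least $(1-\delta/4)m/k$, while $h\le(1-\delta/2)m/k\le(1-\delta/4)\mu$. By Chernoff's inequality and (\ref{2.1}),
$$\dbP(|I|<h)\le\exp(-\delta^2\mu/32)\le\eta.$$
Thus $\dbE\dim V_I\ge(1-\eta)h$. Comparison with (\ref{4.1}) yields $\Delta\log B\le m^4d+2m^5\eta\log B$. Since $\Delta\ge m^6\eta$, we conclude that $d\ge(\Delta/\Lambda)\log B$.
\end{proof}

\section{Major and minor arcs}
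Define the generating functions
$$f_i(\theta)=\dbE\,e(\theta x_i^k)\qquad\text{and}\qquad F(\bfalp)=\prod_{i=1}^mf_i(\bfv_i\cdot\bfalp).$$
Let $\grM(Q)$ be the set of $\theta\in\dbR/\dbZ$ such that $\|q\theta\|\le QB^{-k}$ for some natural number $q\le Q$. Let $\grN(Q)$ be the set of points $\bfalp=\bfa/q+\bfbet B^{-k}$ in $(\dbR/\dbZ)^h$ with $q\le Q$, $(\bfa,q)=1$ and $|\bfbet|\le Q$, where $|\cdot|$ is the maximum norm.

We use the following consequence of \cite[Theorem 1.6]{Woo2012}. Fix $\sigma$ with $0<\sigma\le1/(12Kk^2)$, and let $B^{1/(3K)}\le X\le B$. If
$$\Bigl|\sum_{1\le n\le X}e(\alpha_kn^k+\ldots+\alpha_1n)\Bigr|\ge XB^{-\sigma},$$
then there is a natural number $q$ with
\begin{equation}\label{5.1}
q\le B^{2k\sigma}\qquad\text{and}\qquad\|q\alpha_k\|\le B^{2k\sigma}X^{-k}.
\end{equation}
In the next lemma it matters that the saving does not decrease with $J$. The middle part of the proof follows \cite[Lemma 4.5]{GT}.

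\begin{lemma}\label{lemma5.1}
Fix $0<\kappa\le1$. If $\theta\notin\grM(B^\kappa)$, then $|f_i(\theta)|\le B^{-\kappa/\Lambda}$.
\end{lemma}

\begin{proof}
Put $\tau=\kappa/(50Kk^3)$. It suffices to show that $|f_i(\theta)|\ge2B^{-\tau}$ implies $\theta\in\grM(B^\kappa)$. Write $x_i=yg$, with $g=p_1\cdots p_J$. Then $g\le G=2^JP_1\cdots P_J\asymp B/Y$, and $g$ takes each value with probability $O(G^{-1}(\log B)^J)$.

With probability at least $B^{-\tau}$ over $g$, the mean of $e(\theta g^ky^k)$ over $y$ has modulus at least $B^{-\tau}$. By (\ref{5.1}) and the pigeonhole principle, there is a single $q\le B^{2k\tau}$ such that $\theta'=qM^k\theta$ satisfies
$$\|\theta'g^k\|\ll B^{2k\tau}Y^{-k}$$
for at least $GB^{-3k\tau}$ integers $g\le G$. Put $L=\lfloor Y^kB^{-3k\tau}\rfloor$. By (\ref{2.2}) we have $LB^{-10k^2\tau}\to\infty$. For each of these $g$, the sum $\sum_{n=1}^Le(n\theta'g^k)$ has modulus at least $L/2$. Summing its squared modulus over all $g\le G$, we find that
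$$\sum_{|n|<L}\Bigl|\sum_{g\le G}e(n\theta'g^k)\Bigr|\ge\tfrac14LGB^{-3k\tau}.$$
Hence the inner sum has modulus at least $GB^{-4k\tau}$ for at least $LB^{-4k\tau}$ integers $n\in[1,L)$. Apply (\ref{5.1}) again. There is a single $q'\le B^{8k^2\tau}$ such that $\beta=q'\theta'$ satisfies
$$\|n\beta\|\le\zeta=B^{8k^2\tau}G^{-k}$$
for at least $LB^{-10k^2\tau}$ integers $n\in[1,L)$.

Two of these integers differ by a natural number $n_0\ll B^{10k^2\tau}$, and so $\|n_0\beta\|\le2\zeta$. The largest of them, say $n_1$, is at least $LB^{-10k^2\tau}$. Since $K\ge8$, we have $L\zeta=o(1)$, whence
$$n_1\|n_0\beta\|=\|n_0n_1\beta\|\le n_0\zeta.$$
It follows that $\|n_0\beta\|\ll B^{30k^2\tau-k}$. As $n_0q'qM^k\ll B^{19k^2\tau}$ and $30k^2\tau<\kappa$, this places $\theta$ in $\grM(B^\kappa)$.
\end{proof}

On the major arcs, the free factor $y$ makes the classical theory available. Put $Q^*=B^{1/(20Kh)}$.

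\begin{lemma}\label{lemma5.2}
The first sentence of Theorem \ref{theorem2.1} is true. Moreover, for fixed $H\ge1$ and large $B$, one has
\begin{equation}\label{5.2}
\int_{\grN(Q^*)}|F(\bfalp)|\d\bfalp\ll B^{-kh},\qquad\int_{\grN(Q^*)\setminus\grN(H)}|F(\bfalp)|\d\bfalp\ll H^{-1/2}B^{-kh},
\end{equation}
and, uniformly in $\bfn$,
\begin{equation}\label{5.3}
B^{kh}\int_{\grN(H)}F(\bfalp)e(-\bfalp\cdot\bfn)\d\bfalp=\grS(\bfn)\grJ(\bfn/B^k)+O(H^{-1/2}).
\end{equation}
The implicit constants are independent of $H$.
\end{lemma}

\begin{proof}
Put $S_i(q,c)=q^{-1}\sum_{n=1}^qe(c(b_i+Mn)^k/q)$. Hua's estimate \cite[Theorem 7.1]{Vau1997} gives $S_i(q,c)\ll q^{\eps-1/k}(q,c)^{1/k}$. Let $\bfalp=\bfa/q+\bfbet B^{-k}\in\grN(Q^*)$, and again write $x_i=yg$. On sorting $y$ into residue classes, we see that the mean of $e((\bfv_i\cdot\bfalp)g^ky^k)$ over $y$ equals
\begin{equation}\label{5.4}
S_i(q,(\bfv_i\cdot\bfa)g^k)\,\frac1{2\gamma}\int_{1-\gamma}^{1+\gamma}e\bigl((\bfv_i\cdot\bfbet)(gYz/B)^k\bigr)\d z+O\bigl((Q^*)^2/Y\bigr).
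\end{equation}
The set $\grN(Q^*)$ has measure $O((Q^*)^{2h+1}B^{-kh})$. By (\ref{2.2}), the error terms therefore contribute $o(B^{-kh})$ to our integrals.

We have $(q,cg^k)\le(q,c)(q,g)^k$. The mean of $(q,g)$ is $1$ if $q<P/2$, and is $O((\log B)^J)=O(q^\eps)$ otherwise. After averaging over $g$, the main term of (\ref{5.4}) is thus
$$\ll q^{\eps-1/k}(q,\bfv_i\cdot\bfa)^{1/k}(1+|\bfv_i\cdot\bfbet|)^{-1}.$$
At least $m-h+1\ge h+2$ of the columns satisfy $|\bfv_i\cdot\bfbet|\gg|\bfbet|$, so
\begin{equation}\label{5.5}
\prod_{i=1}^m(1+|\bfv_i\cdot\bfbet|)^{-1}\ll(1+|\bfbet|)^{-h-2}.
\end{equation}

Next, given divisors $g_i$ of $q$, we claim that there are $O(q^h/(g_1\cdots g_m))$ vectors $\bfa$ modulo $q$ with $(\bfa,q)=1$ and $(q,\bfv_i\cdot\bfa)=g_i$ for all $i$. Let $\Pi$ be the product of all the $h\times h$ minors. Consider one prime, with $p^n\|q$ and $p^\nu\|\Pi$, and order the exponents of $p$ in the $g_i$ as $n_1\ge\ldots\ge n_m$. If there is any such $\bfa$, then $n_h\le\nu$. The first $h$ congruences have at most $p^{\nu+nh-n_1-\ldots-n_h}$ solutions modulo $p^n$, and this is at most $p^{(m+1)\nu+nh-n_1-\ldots-n_m}$. The claim follows. Hence, by (\ref{2.1}),
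\begin{equation}\label{5.6}
\sum_{\substack{\bfa\bmod q\\(\bfa,q)=1}}\prod_{i=1}^mq^{-1/k}(q,\bfv_i\cdot\bfa)^{1/k}\ll q^{h-m/k+\eps}\le q^{\eps-2}.
\end{equation}

The bounds (\ref{5.5}) and (\ref{5.6}) give (\ref{5.2}). They also show that the local models have absolutely integrable Fourier transforms. So $\grJ$ and $\sigma_p$ are continuous densities, one has $\sigma_p-1\ll p^{\eps-2}$, and
$$\grS(\bfn)=\sum_{q=1}^\infty\sum_{\substack{\bfa\bmod q\\(\bfa,q)=1}}e(-\bfa\cdot\bfn/q)\prod_{i=1}^mS_i(q,\bfv_i\cdot\bfa).$$
On $\grN(H)$ we have $(g,q)=1$ and $g\equiv1\pmod M$, so that $S_i(q,cg^k)=S_i(q,c)$. By the prime number theorem in progressions, $p_j/P_j$ converges in distribution to the uniform law on $[1-\gamma,1+\gamma]$. Thus (\ref{5.4}) gives, uniformly on $\grN(H)$,
$$f_i(\bfv_i\cdot\bfalp)=S_i(q,\bfv_i\cdot\bfa)\,\dbE\,e((\bfv_i\cdot\bfbet)t_i^k)+o(1),$$
with $t_i$ as in the definition of $\grJ$. We obtain (\ref{5.3}) on integrating, and completing the series and the integral by means of (\ref{5.5}) and (\ref{5.6}).
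\end{proof}

\section{The distribution of a single block}
Lemma \ref{lemma4.1} is not a mean square estimate, so we cannot treat the minor arcs by Bessel's inequality alone. Nor can we spare $h$ variables at once for Lemma \ref{lemma5.1}. We set aside a few variables at a time instead, working with a sequence of arcs of rapidly increasing height.

For $\phi\in\ell^1(\dbZ^h)$ put $\widehat\phi(\bfalp)=\sum_\bfn\phi(\bfn)e(-\bfalp\cdot\bfn)$, so that $\dbE\phi(\bfw)=\int\widehat\phi F$. Define
$$\|\phi\|_2^2=B^{-kh}\sum_\bfn|\phi(\bfn)|^2,\qquad\|\phi\|_*=B^{-kh}\sup|\widehat\phi|,$$
$$\|\phi\|=\max\Bigl\{\sup|\phi|,\ B^{-kh}\sum_\bfn|\phi(\bfn)|\Bigr\}.$$
The last of these norms dominates the other two. Partition $\{1,\ldots,h\}$ into sets $G_1,\ldots,G_K$, possibly empty, each of size at most $\lceil h/K\rceil\le m/K$. For $0\le j\le K$, put
$$\kappa_j=\Lambda^{-4(K-j+1)}\qquad\text{and}\qquad Q_j=B^{\kappa_j}.$$
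We say that $\phi$ has \emph{level} $j$ if, throughout the support of $\widehat\phi$, one has $\bfv_i\cdot\bfalp\in\grM(Q_j^5)$ for all $i\in G_1\cup\ldots\cup G_j$. Every $\phi$ has level $0$.

\begin{lemma}\label{lemma6.1}
Fix $H\ge1$. If $\phi$ has level $j$, then
$$\dbE\phi(\bfw)=\int_{\grN(H)}\widehat\phi(\bfalp)F(\bfalp)\d\bfalp+O\bigl(H^{-1/2}\|\phi\|_*+Q_j^{-6m}\|\phi\|\bigr),$$
with an implicit constant independent of $H$ and $\phi$.
\end{lemma}

\begin{proof}
We use downward induction on $j$. The columns $\bfv_1,\ldots,\bfv_h$ are linearly independent. So if $\phi$ has level $K$, then $\widehat\phi$ is supported in $\grN(O(Q_K^{5h}))\subseteq\grN(Q^*)$, and (\ref{5.2}) gives the result.

Assume the lemma for some $j\ge1$, let $\phi$ have level $j-1$, and write $Q=Q_j$. Around each reduced fraction $a/q$ with $q\le Q$, place a trapezoidal function equal to $1$ within distance $QB^{-k}$ and to $0$ beyond distance $2QB^{-k}$. Their supports are disjoint. Their sum $\chi$ satisfies $0\le\chi\le1$, equals $1$ on $\grM(Q)$, and is supported in $\grM(2Q^2)$. Its Fourier coefficients have absolute sum at most $3Q^2$. Define $\psi$ by
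$$\widehat\psi(\bfalp)=\widehat\phi(\bfalp)\prod_{i\in G_j}\chi(\bfv_i\cdot\bfalp).$$
Then $\widehat\psi=\widehat\phi$ on $\grN(H)$, and
$$\|\psi\|_2\le\|\phi\|_2,\qquad\|\psi\|_*\le\|\phi\|_*,\qquad\|\psi\|\le Q^{3m}\|\phi\|.$$
Since $\grM(X)-\grM(X)\subseteq\grM(2X^2)$, both $\psi$ and $|\psi|^2$ have level $j$. The inductive hypothesis for $|\psi|^2$, together with (\ref{5.2}), gives
\begin{equation}\label{6.1}
\dbE|\psi(\bfw)|^2\ll\|\psi\|_2^2+Q^{-6m}\|\psi\|^2\ll\|\phi\|^2.
\end{equation}

Let $\mathcal I=\{1,\ldots,m\}\setminus G_j$, and let $\mathcal B$ be the event that $\varrho_{\mathcal I}(\bfw_{\mathcal I})>Q^{1/\Lambda}B^{-kh}$. As $\kappa_j/\Lambda\ge\Lambda^2\eta$, Lemma \ref{lemma4.1} shows that $\dbP(\mathcal B)\le Q^{-1/\Lambda^2}$. By Cauchy's inequality and (\ref{6.1}),
\begin{equation}\label{6.2}
\dbE\bigl[1_{\mathcal B}\,(\phi-\psi)(\bfw)\bigr]\ll Q^{-1/(2\Lambda^2)}\|\phi\|.
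\end{equation}
The complementary event is independent of the $x_i$ with $i\in G_j$. Its contribution to $\dbE(\phi-\psi)(\bfw)$ is therefore
\begin{equation}\label{6.3}
\int_{(\dbR/\dbZ)^h}(\widehat\phi-\widehat\psi)(\bfalp)\,T(\bfalp)\prod_{i\in G_j}f_i(\bfv_i\cdot\bfalp)\d\bfalp,
\end{equation}
where $T(\bfalp)=\dbE[(1-1_{\mathcal B})e(\bfalp\cdot\bfw_{\mathcal I})]$. Parseval's identity gives $\int|T|^2\le Q^{1/\Lambda}B^{-kh}$. Wherever $\widehat\phi\ne\widehat\psi$, some $\bfv_i\cdot\bfalp$ with $i\in G_j$ lies outside $\grM(Q)$. By Lemma \ref{lemma5.1}, the product in (\ref{6.3}) then has modulus at most $Q^{-1/\Lambda}$. Since $|\widehat\phi-\widehat\psi|\le|\widehat\phi|$, Schwarz's inequality bounds (\ref{6.3}) by $Q^{-1/(2\Lambda)}\|\phi\|_2$.

Combining this with (\ref{6.2}), we have
$$\dbE\phi(\bfw)=\dbE\psi(\bfw)+O\bigl(Q^{-1/(2\Lambda^2)}\|\phi\|\bigr).$$
Now apply the inductive hypothesis to $\psi$. This gives the required main term, with error $O(H^{-1/2}\|\phi\|_*+Q^{-3m}\|\phi\|)$. Since $Q_{j-1}^{6m}\le Q^{1/(2\Lambda^2)}$, the induction is complete.
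\end{proof}

We can now finish the proof of Theorem \ref{theorem2.1}. Let $\phi(\bfn)$ be the sign of $\varrho(\bfn)-B^{-kh}\grS(\bfn)\grJ(\bfn/B^k)$. It vanishes outside a box of side $O(B^k)$, so $\|\phi\|\ll1$. Lemma \ref{lemma6.1} with $j=0$, combined with (\ref{5.3}), gives
$$\sum_\bfn\phi(\bfn)\varrho(\bfn)=B^{-kh}\sum_\bfn\phi(\bfn)\grS(\bfn)\grJ(\bfn/B^k)+O(H^{-1/2})$$
for large $B$. As $H$ is arbitrary, the theorem follows.

\section{Systems with several blocks}
We turn to Theorem \ref{theorem1.2}. Write the equations $E_j$ in the form
\begin{equation}\label{7.1}
M_{jj}\bfx_j^k=\bfn_j,
\end{equation}
where $\bfn_j$ is a function of $\bfx_0,\ldots,\bfx_{j-1}$. We fill the $j$th block with independent test variables, defined with $m=m_j$ and with parameters $\gamma_j$ and $M_j$. Let $\mu_j$ be the distribution of $\bfx_j$, and $\varrho_{jl}$ that of $M_{jl}\bfx_j^k$. Theorem \ref{theorem2.1} applies to every $M_{jl}$ with at least one row, and we write $\grS_{jl}$ and $\grJ_{jl}$ for the associated densities. If there are no rows, we take $\varrho_{jl}=\grS_{jl}=\grJ_{jl}=1$.

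\begin{lemma}\label{lemma7.1}
After changing the signs of some variables, the fixed data of the test variables may be chosen so that all their values satisfy
$$\bfx/B\in U_\infty,\qquad\bfx\in U_p\ \text{for all }p,\qquad\grS_{jj}(\bfn_j)\grJ_{jj}(\bfn_j/B^k)\gg1\quad(0\le j\le t).$$
\end{lemma}

\begin{proof}
The coefficient matrix is block triangular, and each $M_{jj}$ keeps full rank when a column is deleted. Hence the solutions with a vanishing coordinate form an algebraic set of dimension at most $s-R-1$. Near a non-singular solution, the real or $p$-adic solutions form a manifold of dimension $s-R$. So there are solutions $\bfxi\in U_\infty$ and $\bfxi_p\in U_p$ with no vanishing coordinate. Changes of sign preserve our hypotheses, and allow us to assume that every $\xi_i$ is positive.

For $p\nmid M_j$, the factor $\sigma_p$ of $\grS_{jj}$ does not depend on the choice of test variables. By Theorem \ref{theorem2.1}, there is thus a finite set $\mathcal S$ of primes such that $\prod_{p\notin\mathcal S}\sigma_p\ge\frac12$ for each $j$, provided that $M_j$ is composed of primes in $\mathcal S$. Include in $\mathcal S$ all $p$ with $U_p\ne\dbZ_p^s$. We take $M_j$ to be a power of $\prod_{p\in\mathcal S}p$, and choose the residues $b_i$ in the $j$th block to agree with $\bfxi_p$ modulo $M_j\dbZ_p$ for each $p\in\mathcal S$.

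Now choose $\gamma_j$ and $M_j$ in the order $j=t,t-1,\ldots,0$. The map $\bfx_j\mapsto M_{jj}\bfx_j^k$ is a submersion at the $j$th blocks of $\bfxi$ and of $\bfxi_p$. Near these points, the local models of the test variables have densities bounded below. So, once $\gamma_j$ and $M_j$ are fixed, the implicit function theorem shows that $\grJ_{jj}$ and the $\sigma_p$ with $p\in\mathcal S$ are bounded below on neighbourhoods of the images of these points. Since $\bfxi$ and $\bfxi_p$ satisfy (\ref{7.1}), the vectors $\bfn_j/B^k$ and $\bfn_j$ lie in these neighbourhoods if, for all $i<j$, we take $\gamma_i$ small enough and $M_i$ large enough. The same choices ensure that $\bfx/B\in U_\infty$ and $\bfx\in U_p$.
\end{proof}

\begin{lemma}\label{lemma7.2}
Independent test variables chosen as in Lemma \ref{lemma7.1} satisfy $(\ref{1.2})$ with probability $\gg B^{-kR}$.
\end{lemma}

\begin{proof}
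Write $X=B^k$. By Theorem \ref{theorem2.1} and Lemma \ref{lemma7.1}, there is a constant $c\in(0,1)$ with the following two properties.
\begin{itemize}
\item[(a)] Only $o(X^{|E_j|})$ of the possible values of $\bfn_j$ satisfy $\varrho_{jj}(\bfn_j)<cX^{-|E_j|}$.
\item[(b)] For $l>j$, the set of $\bfx_j$ with $\varrho_{jl}(M_{jl}\bfx_j^k)>c^{-1}X^{-|E_j|-|E_{jl}|}$ has $\mu_j$-measure $o(1)$.
\end{itemize}
We construct a solution by a random process with stages $j=0,\ldots,t$. At stage $j$ the vector $\bfn_j$ is known. We stop if the inequality in (a) holds. Otherwise we draw $\bfx_j$ from $\mu_j$ conditioned on (\ref{7.1}). We then stop if the inequality in (b) holds for some $l>j$.

Fix $j$ and a vector $\bfn$. For $i<j$, the coordinates of $\bfn_j$ indexed by $E_{ij}$ depend only on $\bfx_0,\ldots,\bfx_i$. Given the history before stage $i$, these coordinates and $\bfn_i$ together determine $M_{ij}\bfx_i^k$. So the conditional probability that the process survives stage $i$, and that these coordinates agree with those of $\bfn$, is at most
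$$\frac{c^{-1}X^{-|E_i|-|E_{ij}|}}{cX^{-|E_i|}}=c^{-2}X^{-|E_{ij}|}.$$
The sets $E_{ij}$ partition $E_j$. On multiplying these bounds, we find that
\begin{equation}\label{7.3}
\dbP(\text{stage $j$ is reached and }\bfn_j=\bfn)\le c^{-2j}X^{-|E_j|}.
\end{equation}
By (a), the first test at stage $j$ therefore stops the process with probability $o(1)$. By (\ref{7.3}) again, a given $\bfx_j$ is drawn with probability at most $c^{-2j-1}\mu_j(\bfx_j)$. By (b), the second test also stops the process with probability $o(1)$.

Thus, with probability $1-o(1)$, the process produces a solution of (\ref{1.2}). Any particular solution is produced with probability at most
$$\prod_{j=0}^t\frac{\mu_j(\bfx_j)}{cX^{-|E_j|}}=c^{-t-1}X^R\prod_{j=0}^t\mu_j(\bfx_j).$$
The lemma follows on summing over all solutions.
\end{proof}

It remains to count. Let $J^*$ be the sum of the numbers $J$ over all $s$ variables. For each variable we have $|\Omega|\gg B(\log B)^{-J}$. So Lemma \ref{lemma7.2} supplies $\gg B^{s-kR}(\log B)^{-J^*}$ tuples of factors that yield solutions, uniformly in the $J^*$ parameters $P_j$. Let each of these parameters run through the numbers $4^aP$ in $[P,P^{1+\eta}]$, with $a\in\dbZ$. There are $\gg(\log B)^{J^*}$ choices, and different choices give disjoint sets of tuples. An integer of size $O(B)$ has $O(1)$ prime factors exceeding $P/2$, so each solution arises from $O(1)$ tuples. We obtain $\gg B^{s-kR}$ distinct solutions, and by Lemma \ref{lemma7.1} they lie in the prescribed open sets. This proves Theorem \ref{theorem1.2}, and with it Theorem \ref{theorem1.1}.

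\section{Further applications}
Theorem \ref{theorem1.2} does not require a block common to all the equations. Consider a system with one equation for each pair of blocks,
$$\phi_{ij}(\bfx_i)+\psi_{ij}(\bfx_j)=0\qquad(0\le i<j\le t),$$
where $\phi_{ij}$ and $\psi_{ij}$ are diagonal forms of degree $k$. Here $|E_j|=j$ and $|E_{ij}|=1$. Give the $j$th block $\lceil(1+\delta)k(j+1)+C(\delta)k\log k\rceil$ variables. For coefficients outside a proper algebraic subset, the system is $\delta$-ample. Its total degree is $D=\frac12kt(t+1)$, so Theorem \ref{theorem1.2} applies with $s=(1+\delta)D+O_{k,\delta}(\sqrt D)$. The same is true if arbitrary diagonal forms in $\bfx_0,\ldots,\bfx_{i-1}$ are added to the equation indexed by $(i,j)$.

At the other extreme, a highly non-singular system of $r$ equations has no block structure, and we can only cut it into two halves. The case $t=1$ of Theorem \ref{theorem1.1} then gives the non-singular Hasse principle for $s\ge2\lceil(1+\delta)kr\rceil$ and $r\ge C(\delta)\log k$. Thus for these systems the method comes within a factor $1+\delta$ of the convexity barrier in every degree, but does not cross it.

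Finally, Theorem \ref{theorem2.1} shows that a highly non-singular system of $h$ diagonal forms of degree $k$ in $m\ge\max\{(1+\delta)kh,\,C(\delta)k\log k\}$ variables takes $\gg B^{kh}$ distinct values at the integer points of $[1,B]^m$. This is impossible when $m<kh$.

\begin{thebibliography}{99}

\bibitem{BMW}
T. Browning, R. Munshi and V. Y. Wang, \emph{Beyond the square-root barrier: cubic forms of Perazzo type}, arXiv:2604.19045.

\bibitem{BW}
J. Br\"udern and T. D. Wooley, \emph{Subconvexity for additive equations: pairs of undenary cubic forms}, J. Reine Angew. Math. \textbf{696} (2014), 31--67.

\bibitem{BW2016}
J. Br\"udern and T. D. Wooley, \emph{The Hasse principle for systems of diagonal cubic forms}, Math. Ann. \textbf{364} (2016), 1255--1274.

\bibitem{CD}
S. Chow and R. Dietmann, \emph{A linear bound in Waring's problem}, arXiv:2611.29821.

\bibitem{Dav}
M. Davidson, \emph{Linear bounds and restricted moments in Waring's problem}, arXiv:2611.38306.

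\bibitem{GT}
B. Green and T. Tao, \emph{The quantitative behaviour of polynomial orbits on nilmanifolds}, Ann. of Math. (2) \textbf{175} (2012), 465--540.

\bibitem{KLM}
N. Kam\v{c}ev, A. Liebenau and N. Morrison, \emph{Towards a characterisation of Sidorenko systems}, arXiv:2107.14413.

\bibitem{PW}
Y. Polyanskiy and Y. Wu, \emph{Strong data-processing inequalities for channels and Bayesian networks}, Convexity and Concentration, pp. 211--249, Springer, New York, 2017.

\bibitem{Sam}
A. Samorodnitsky, \emph{On the entropy of a noisy function}, IEEE Trans. Inform. Theory \textbf{62} (2016), 5446--5464.

\bibitem{Vau1989}
R. C. Vaughan, \emph{A new iterative method in Waring's problem}, Acta Math. \textbf{162} (1989), 1--71.

\bibitem{Vau1997}
R. C. Vaughan, \emph{The Hardy--Littlewood method}, 2nd edition, Cambridge University Press, Cambridge, 1997.

\bibitem{Woo2012}
T. D. Wooley, \emph{Vinogradov's mean value theorem via efficient congruencing}, Ann. of Math. (2) \textbf{175} (2012), 1575--1627.

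\bibitem{WooHK}
T. D. Wooley, \emph{Subconvexity and the Hilbert--Kamke problem}, arXiv:2201.02699.

\bibitem{WooV}
T. D. Wooley, \emph{Subconvexity in inhomogeneous Vinogradov systems}, arXiv:2202.14003.

\end{thebibliography}
\end{document}
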